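\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\V}{\mathbf V}
\newcommand{\A}{\mathcal A}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Pot}{\mathfrak P}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator*{\slim}{s-lim}

\title[Wave operators for time-dependent potentials]{The Sharp $L^p$ Range of Wave Operators for Time-Dependent Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P25, 47A40, 35Q41, 81U05, 42B15}

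\begin{document}
\begin{abstract}
We prove $L^p$ bounds, with no energy cutoff, for the wave operator
$$W=\slim_{t\to\infty}U(0,t)e^{it\Delta}$$
of $-\Delta+V(t,x)$ in $\R^d$, $d\ge3$. Here $V$ is a finite sum of Schwartz potentials of any size, which move with constant velocities and change shape over time.

If the shapes are H\"older continuous of order $\alpha$ in $\log t$, and the limiting Hamiltonians have no eigenvalues or zero resonances, then $W$ and $W^*$ are bounded on $L^p$ for $|1/p-1/2|<\alpha$. This range is optimal up to its endpoints.

If the shapes are smooth in $\log t$, then negative eigenvalues are allowed and the bounds hold for $1\le p\le\infty$. This covers charge transfer Hamiltonians.

For a nonconstant time-periodic potential, $W$ is unbounded on $L^p$ for every $p\ne2$.

The proof combines an operator-valued Wiener theorem with the pseudoconformal symmetry of the free equation.
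\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $d\ge3$ and $H_0=-\Delta$. We consider the equation $i\partial_tu=(H_0+V(t))u$ in $\R^d$, where
\begin{equation}\label{pot}
V(t,x)=\sum_{j=1}^M V_j(t,x-tb_j).
\end{equation}
The velocities $b_j\in\R^d$ are distinct. Each $t\mapsto V_j(t)$ is a bounded measurable map from $[0,\infty)$ into the real-valued functions of the Schwartz space $\Sc$. The case $M=1$, $b_1=0$ is that of one localized time-dependent potential.

Let $U(t,s)$ be the unitary propagator. By Cook's argument, the wave operator
\begin{equation}\label{wave}
W=\slim_{t\to+\infty}U(0,t)e^{-itH_0}
\end{equation}
exists and is an isometry of $L^2$.

A \emph{limit potential} is an accumulation point in $\Sc$, as $t\to\infty$, of one of the families $V_j(t)$. These families need not converge. We say that \emph{zero is regular} for $Q\in\Sc$ if the equation $\psi+(-\Delta)^{-1}Q\psi=0$ has no nonzero solution in $\langle x\rangle^dL^2$. This is the usual absence of an eigenvalue or resonance at zero.

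\begin{theorem}\label{main}
Let $0<\alpha\le1$ and suppose that, for some $t_0>0$,
\begin{equation}\label{holder}
\|V_j(t)-V_j(s)\|_{L^\infty}\le C|\log(t/s)|^\alpha,\qquad t,s\ge t_0,\quad 1\le j\le M.
\end{equation}
Suppose that, for every limit potential $Q$, zero is regular and $H_0+Q$ has no negative eigenvalues. Then $W$ is unitary, and
\begin{equation}\label{bound}
\|Wf\|_{L^p}+\|W^*f\|_{L^p}\les\|f\|_{L^p},\qquad f\in L^2\cap L^p,
\end{equation}
for every $p\in[1,\infty]$ with $|1/p-1/2|<\alpha$.
\end{theorem}

The spectral hypothesis holds whenever $V_j\ge0$, whatever the size of $V_j$. The values $p=1,\infty$ are included as soon as $\alpha>1/2$. With more regularity in time, bound states can be admitted.

\begin{theorem}\label{boundstates}
Suppose that, for every $m\ge0$, the functions $(t\partial_t)^mV_j(t)$, $t\ge t_0$, are bounded in $\Sc$. Suppose that zero is regular for every limit potential. Then \eqref{bound} holds for $1\le p\le\infty$.
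\end{theorem}

The range in Theorem \ref{main} cannot be enlarged beyond its endpoints, in any dimension and however small the potential is.

\begin{theorem}\label{sharp}
Let $0<\alpha<1/2$, let $Q\in\Sc$ be real and nonzero, and let $V(t,x)=t^{-\alpha}\cos t\;Q(x)$ for $t\ge1$. Then $V$ satisfies the hypotheses of Theorem \ref{main}, and $W$ is unbounded on $L^p$ whenever $|1/p-1/2|>\alpha$.
\end{theorem}

\noindent{\bfseries Interpretation.} The exponent has the following heuristic explanation. Suppose that a particle leaves $y$ at time zero and bounces elastically off a small obstacle travelling along the ray $x=tb$. Afterwards it moves as though it had started from a point $x$ with $|x|\approx|y|$. So the kernel of $W$ should concentrate near the sphere $|x|=|y|$. Proposition \ref{structure} gives a precise form of this statement.

If the obstacle also oscillates $k$ times between times $T$ and $2T$, the collision is inelastic, and the shell around that sphere becomes $k$ times thicker. In $L^p$ this costs a factor $k^{|1/p-1/2|}$. Condition \eqref{holder} limits the amplitude of such an oscillation to $k^{-\alpha}$.

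\subsection{Overview and history of the problem}
For time-independent potentials, the $L^p$ boundedness of wave operators in dimensions $d\ge3$ is due to Yajima \cite{Y95}. In $\R^3$, Beceanu \cite{B14} and Beceanu--Schlag \cite{BS} wrote the wave operators as integrable combinations of isometries and bounded multipliers. For recent work on the endpoints $p=1,\infty$ see Cheng--Miao--Yao \cite{CMY}. For long-range potentials, Hoshiya--Taira \cite{HT} show that modified wave operators can be unbounded for all $p\ne2$.

These results rest on the spectral theory of one fixed operator, which is unavailable when $V$ depends on time. What is known in that case can be summarized as follows.

\begin{list}{}{\leftmargin=1.6em\labelwidth=1.2em}
\item[1.] Dispersive estimates for small time-dependent potentials were proved by Rodnianski--Schlag \cite{RS}. Strichartz estimates for certain large ones were proved by Beceanu \cite{B11}.
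\item[2.] For time-periodic potentials, asymptotic completeness goes back to Yajima \cite{Y77}. Local decay and Strichartz estimates are in \cite{GJY} and \cite{Go}.
\item[3.] For charge transfer Hamiltonians, where $M\ge2$ and the $V_j$ do not depend on time, asymptotic completeness is in \cite{Y80} and \cite{Gr}. Dispersive estimates are due to Rodnianski--Schlag--Soffer \cite{RSS}.
\item[4.] The closest earlier work is that of Soffer--Wu \cite{SW1}, who proved $L^p$ bounds for time-dependent wave operators in $\R^3$. Their main class, the potentials of Mikhlin type, is defined by bounds on $\langle t\rangle^m\partial_t^mV$ for all $m$. For large potentials, their bounds carry a cutoff to energies high enough for the Born series to converge. The sequel \cite{SW2} treats low energies for time-independent potentials, as a step toward the time-dependent case.
\end{list}

To our knowledge, it has remained open whether the cutoff can be removed for large time-dependent potentials, and how much regularity in time is needed. We also know of no $L^p$ bounds, $p\ne2$, for the wave operators of charge transfer models. Theorems \ref{main}--\ref{sharp} answer these questions for Schwartz potentials. The high-energy results of \cite{SW1} require less regularity in space and no spectral condition, so they are not contained in ours.

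The method starts from the idea of \cite{B14}; see also \cite{B11, BG}. The Born series diverges for large $V$, but its sum can be identified as an inverse in a Banach algebra of operator-valued kernels. Wiener's theorem produces that inverse from the Fredholm alternative at each energy. The full wave operator is then estimated like a first Born term.

Two additions are needed here. First, our kernels are not convolutions in time, so we localize in time as well as in energy. As in \cite{B14}, one part of the operator becomes small only after it is squared. Second, the structure formula of \cite{B14} is replaced by a symmetry. Conjugating $W$ by $e^{i\theta|x|^2}$ amounts to sliding the potential along the rays $x/t=\text{const}$. Regularity along these rays therefore gives decay of the kernel of $W$ in the variable $|x|^2-|y|^2$.

We borrow several other devices. The pseudoconformal transformation and the operator $x+2it\nabla$ are classical; see \cite{GV}. Lemma \ref{finite} is the cancellation used by Journ\'e--Soffer--Sogge \cite{JSS}. The passage from weighted $L^2$ bounds to $L^p$ bounds follows the proofs of the multiplier theorems in \cite{Ho, CT}. Bound states are handled by an absorbing term, as in \cite{B11}, together with the iterated adiabatic projections of Nenciu \cite{Ne}. Theorem \ref{periodic} uses the high-velocity limit of Enss--Weder \cite{EW}.

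\subsection{Further research directions}
We do not decide the endpoint $|1/p-1/2|=\alpha$. We also do not know what range of $p$ remains when bound states are present and the potential is only H\"older continuous in time.

No attempt is made to minimize the decay and smoothness in $x$. The method does not apply as it stands to $d\le2$, or to limit potentials for which zero is not regular.

\subsection{Extensions and applications. The scattering operator}
When $V$ is defined for all $t\in\R$, write $W_+=W$ and let $W_-$ be the limit \eqref{wave} as $t\to-\infty$. Let $S=W_+^*W_-$. Complex conjugation turns $W_-$ into the operator $W_+$ of the potential $V(-t,x)$. So the theorems above apply to $W_-$, under the corresponding hypotheses at $-\infty$. In particular, Theorem \ref{boundstates} gives the following.

\begin{corollary}
Let $V(t,x)=\sum_jQ_j(x-y_j-tb_j)$, with distinct velocities $b_j$ and real $Q_j\in\Sc$. Suppose that zero is regular for each $Q_j$. Then $W_\pm$, $W_\pm^*$, $S$, and the projections $W_\pm W_\pm^*$ onto the free channels are bounded on $L^p$ for $1\le p\le\infty$.
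\end{corollary}

Periodic potentials correspond formally to $\alpha=0$. For them the answer is always negative, and no spectral condition is needed.

\begin{theorem}\label{periodic}
Let $t\mapsto V(t)$ be a continuous periodic map from $\R$ into the real Schwartz functions. If $W$ is bounded on $L^p$ for some $p\in[1,\infty]$, $p\ne2$, then $V$ does not depend on $t$.
\end{theorem}

\section{Proof of the statements}
\subsection{Notations}
For a Schwartz function $\phi$, let $\|\phi\|_N=\max_{|\nu|\le N}\sup\langle x\rangle^N|\partial^\nu\phi|$.

To deal with bound states we must allow some nonlocal potentials. Let $\Pot$ be the space of operators $Q=Q'+Q''$, where $Q'$ is multiplication by a complex Schwartz function and $Q''$ has a Schwartz kernel. Its seminorms are $\|Q\|_N=\|Q'\|_N+\|Q''\|_N$. We abbreviate $\|Q\|_*=\|Q\|_{4d}$. Bounded subsets of $\Pot$ are precompact.

Let
$$X=(\langle x\rangle^dL^2)^M,\qquad X^*=(\langle x\rangle^{-d}L^2)^M,$$
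with the $L^2$ pairing. We use the same letters for a single component. Then $\|Q\|_{X\to X^*}\les\|Q\|_*$.

A \emph{potential matrix} is a diagonal matrix $\V(t)=\operatorname{diag}(\V_1(t),\dots,\V_M(t))$ whose entries are bounded measurable functions of $t$ with values in $\Pot$. It is \emph{admissible} if it is continuous and vanishes for $t\le2$.

Define
$$A_j(t)=e^{-itH_0}e^{-ib_j\cdot x/2},\qquad A(t)f=(A_j(t)f)_{j=1}^M,\qquad E(t,s)=A(t)A(s)^*.$$
Let $\Omega(t,s)$ be the propagator of
\begin{equation}\label{inter}
i\partial_t\phi=A(t)^*\V(t)A(t)\phi.
\end{equation}
By Galilean invariance, $A_j(t)^*V_j(t)A_j(t)=e^{itH_0}V_j(t,\cdot-tb_j)e^{-itH_0}$. Thus, when $\V=\operatorname{diag}(V_j)$,
$$\Omega(t,s)=e^{itH_0}U(t,s)e^{-isH_0},\qquad W=\slim_{t\to\infty}\Omega(0,t).$$

Finally, $R_0(z)=(H_0-z)^{-1}$, and $\Gamma_t(x)=(4\pi it)^{-d/2}e^{i|x|^2/4t}$ is the kernel of $e^{-itH_0}$.

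\subsection{Preliminary lemmas}
The first lemma shows that bounded time intervals play no role.

\begin{lemma}\label{finite}
For every potential matrix and $1\le p\le\infty$, $\|\Omega(t,s)\|_{L^p\to L^p}\le e^{C|t-s|}$. Changing $V$ on a bounded time interval multiplies $W$ on the left by an operator that is invertible on every $L^p$.
\end{lemma}
\begin{proof}
Each $Q\in\Pot$ is an integral of the operators $f\mapsto e^{ix\cdot\xi}f(x-a)$ against a finite measure, whose mass is controlled by a seminorm of $Q$. Conjugation by $A_j(t)$ maps each such operator to a unimodular multiple of another one. Hence $A(t)^*\V(t)A(t)$ is bounded on $L^p$, uniformly in $t$. Summing the Dyson series of \eqref{inter} gives the first claim.

If $V=\tilde V$ for $t\ge t_1$, then $W=\Omega(0,t_1)\tilde\Omega(t_1,0)\tilde W$. This gives the second.
\end{proof}

With $b=b_l-b_j$, the entry $E_{jl}(t,s)$ is a unitary operator with kernel
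\begin{equation}\label{Ekernel}
E_{jl}(t,s)(x,x')=e^{ib\cdot x/2-it|b|^2/4}\,\Gamma_{t-s}(x-tb-x').
\end{equation}
Since $\langle x\rangle^{-d}\in L^2$, the operator $E(t,s):X^*\to X$ is Hilbert--Schmidt and depends continuously on $(t,s)$ for $t\ne s$. Moreover,
\begin{equation}\label{Edecay}
\|E(t,s)\|_{X^*\to X}\les\langle t-s\rangle^{-d/2}.
\end{equation}

From now on, functions of time are defined on $[1,\infty)$ unless stated otherwise. Put $(Af)(t)=A(t)f$, so that $A^*F=\int A(t)^*F(t)\,dt$. The operator $AA^*$ has the kernel $E$, and $d/2>1$. Hence Young's inequality gives the local smoothing estimates
\begin{equation}\label{smoothing}
\|Af\|_{L^2_tX}\les\|f\|_{L^2},\qquad\|A^*F\|_{L^2}\les\|F\|_{L^2_tX^*}.
\end{equation}

We also use the inequality
\begin{equation}\label{weights}
\int_1^\infty\langle t-s\rangle^{-d/2}s^a\,ds\les t^a,\qquad t\ge1,\quad -\frac d2\le a<\frac d2-1.
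\end{equation}
It follows by splitting the integral at $s=t/2$ and $s=2t$.

The formula $R_0(z)=i\int_0^\infty e^{iz\sigma}e^{-i\sigma H_0}d\sigma$ shows that $R_0(z):X^*\to X$ extends continuously to $\Imag z\ge0$, with compact values.

\begin{lemma}\label{symbol}
Let $Q\in\Sc$ be real, and suppose that zero is regular for $Q$. Let $P$ be the projection onto the negative spectral subspace of $H_0+Q$. Then $1+R_0(z)(Q-iP)$ is invertible on $X$ whenever $\Imag z\ge0$.
\end{lemma}
\begin{proof}
The range of $P$ is spanned by finitely many Schwartz eigenfunctions, so $P\in\Pot$. By the Fredholm alternative it suffices to prove injectivity.

Suppose that $\psi+R_0(z)(Q-iP)\psi=0$. Then $(H_0+Q-iP-z)\psi=0$. Pairing with an eigenfunction $\varphi$ of eigenvalue $e<0$ gives $(e-i-z)\langle\psi,\varphi\rangle=0$. Hence $P\psi=0$ and $\psi+R_0(z)Q\psi=0$.

If $z=0$, then $\psi=0$ by hypothesis. If $z\notin[0,\infty)$, then $\psi\in H^2$ solves $(H_0+Q)\psi=z\psi$ and $P\psi=0$, so $\psi=0$. If $z>0$, we use two classical theorems on real short-range potentials. By Agmon \cite{Ag}, every solution of $\psi+R_0(z+i0)Q\psi=0$ lies in $L^2$. By Kato \cite{Ka}, $H_0+Q$ has no positive eigenvalues. So $\psi=0$ in this case too.
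\end{proof}

\subsection{Spaces of kernels and Wiener's theorem}
For an interval $I$, let $\A(I)$ be the space of measurable kernels $k(t,s)\in\mathcal B(X)$, $t,s\in I$, that vanish for $t<s$ and satisfy
$$\|k\|_\A:=\sup_{t,s}\langle t-s\rangle^{d/2}\|k(t,s)\|<\infty.$$
Under composition this is a Banach algebra, up to a constant factor in the norm. We adjoin a unit $1$. We also use the weaker, submultiplicative norm
$$|k|=\inf\big\{\|\kappa\|_{L^1}\ \big|\ \|k(t,s)\|\le\kappa(t-s)\text{ for all }t,s\big\}\les\|k\|_\A.$$

The composition $(kl)(t,s)$ involves only times between $s$ and $t$. So restriction to a subinterval commutes with products and inverses. On a bounded interval, the Neumann series of any $k\in\A$ converges, as for every Volterra operator with bounded kernel. Thus $1+k$ always has a unique inverse $1+r$ with $r$ locally bounded, and only the decay of $r$ is in question. In particular, a one-sided inverse in $1+\A$ is the inverse.

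\begin{lemma}\label{neumann}
If $k\in\A$ and $|k|<1$, then $1+k$ is invertible in $1+\A$.
\end{lemma}
\begin{proof}
If $t-s$ is a sum of $n$ nonnegative increments, one of them is at least $(t-s)/n$. Hence $\|k^n\|_\A\le n^{1+d/2}\|k\|_\A|k|^{n-1}$, and the Neumann series converges in $\A$.
\end{proof}

The next statement is the operator-valued Wiener theorem, which goes back to Bochner--Phillips \cite{BP}. We include the localization proof used in \cite{B11, B14}. Write $\hat g(z)=\int e^{iz\sigma}g(\sigma)\,d\sigma$.

\begin{theorem}\label{wiener}
Let $g(t-s)$ be a convolution kernel in $\A(\R)$, with $g$ Bochner integrable. If $1+\hat g(z)$ is invertible for all $z$ with $\Imag z\ge0$, then $1+g$ has an inverse $1+r$, where $r$ is a convolution kernel in $\A(\R)$.
\end{theorem}
\begin{proof}
Choose $\varphi\in\Sc(\R)$ with $\hat\varphi=1$ on $[-1,1]$, and put $\varphi_{\delta,\lambda}(\sigma)=\delta e^{-i\lambda\sigma}\varphi(\delta\sigma)$. By continuity of translations in $L^1$ and dominated convergence,
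$$\lim_{\delta\to\infty}\|g-\varphi_{\delta,0}*g\|_{L^1}=0,\qquad
\lim_{\delta\to0}\|\varphi_{\delta,\lambda}*g-\varphi_{\delta,\lambda}\,\hat g(\lambda)\|_{L^1}=0.$$
Take $\hat\varphi$ compactly supported. Then, near infinity, $1+\hat g$ is $1$ plus the transform of a small $L^1$ function. Near each $\lambda\in\R$, it is the invertible constant $1+\hat g(\lambda)$ plus the transform of an arbitrarily small $L^1$ function. Neumann series give local inverses. A finite partition of unity then gives $r\in L^1$ with $1+\hat r=(1+\hat g)^{-1}$ on $\R$.

The function $(1+\hat g(z))^{-1}-1$ is holomorphic in the upper half-plane, continuous up to the boundary, and tends to zero at infinity. Hence $r$ is supported in $[0,\infty)$.

To obtain pointwise decay, approximate $r$ in $L^1$ by a bounded function $r'$ with compact support in $[0,\infty)$. Then $(1+r')(1+g)=1+e$, where $e\in\A$ and
$$|e|\le\|r'-r\|_{L^1}(1+\|g\|_{L^1})<1.$$
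Lemma \ref{neumann} completes the proof.
\end{proof}

Define the retarded and advanced operators
$$G_\ret F(t)=i\int_1^tE(t,s)F(s)\,ds,\qquad G_\adv F(t)=-i\int_t^\infty E(t,s)F(s)\,ds.$$
They are adjoint to each other.

\begin{definition}
An admissible $\V$ has \emph{local decay} if $1+G_\ret\V$ is invertible in $1+\A([1,\infty))$.
\end{definition}

Since $\A$ is a Banach algebra, local decay persists, with uniform constants, under perturbations of $\V$ that are small in $\sup_t\|\cdot\|_*$.

\begin{proposition}\label{decay}
Let $\V$ be admissible and suppose that $\|\V(t)-\V(s)\|_*\les|\log(t/s)|^\alpha$ for some $\alpha>0$. Suppose that every accumulation point of every $\V_j(t)$, as $t\to\infty$, has the form $Q-iP$ of Lemma \ref{symbol}. Then $\V$ has local decay.
\end{proposition}
\begin{proof}
Split $k=G_\ret\V$ into its diagonal and off-diagonal parts, $k=k^d+k^o$. We first work on $[t_1,\infty)$, with $t_1$ large.

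\emph{Step 1: the diagonal part.} Consider one component, and omit its index. For $Q\in\Pot$, let $g_Q(\sigma)=ie^{-i\sigma H_0}Q$ for $\sigma>0$. Then $\hat g_Q(z)=R_0(z)Q$.

By Lemma \ref{symbol} and Theorem \ref{wiener}, $1+g_Q$ has an inverse $1+r_Q\in1+\A$ whenever $Q$ is an accumulation point of $\V(t)$. These points form a compact set, which $\V(t)$ approaches. Inversion is continuous in $\A$. Hence $r_{\V(t)}$ exists and is bounded in $\A$ for large $t$.

Put $r(t,s)=r_{\V(t)}(t-s)$, and write $(1+r)(1+k^d)=1+e$. Subtracting the identity $r_Q+g_Q+r_Q*g_Q=0$, with $Q=\V(t)$, gives
$$e(t,s)=g_{\V(s)-\V(t)}(t-s)+\int_s^tr_{\V(t)}(t-\tau)\,g_{\V(s)-\V(t)}(\tau-s)\,d\tau.$$
Therefore
$$\|e(t,s)\|\les\langle t-s\rangle^{-d/2}\min\Big(1,\Big(\frac{t-s}{t_1}\Big)^\alpha\Big).$$
So $|e|\to0$ as $t_1\to\infty$. By Lemma \ref{neumann}, $(1+k^d)^{-1}=1+r^d$ with $r^d\in\A([t_1,\infty))$. Increasing $t_1$ further only restricts $r^d$, so it does not increase its norm.

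\emph{Step 2: two consecutive interactions.} We claim that $|k^ok^d|+|k^ok^o|\to0$ as $t_1\to\infty$. Fix indices $j\ne l$ and $m$, and set
$$\varepsilon(\sigma_1,\sigma_2)=\sup_{\tau\ge t_1}\big\|E_{jl}(\tau+\sigma_1,\tau)\V_l(\tau)E_{lm}(\tau,\tau-\sigma_2)\big\|_{X^*\to X}.$$
It suffices to show that $\int_0^\infty\!\int_0^\infty\varepsilon\,d\sigma_1d\sigma_2\to0$. By \eqref{Edecay}, $\varepsilon\les\langle\sigma_1\rangle^{-d/2}\langle\sigma_2\rangle^{-d/2}$. So we need only prove that $\varepsilon\to0$ almost everywhere.

Fix $\sigma_1,\sigma_2>0$, and put $b=b_l-b_j\ne0$ and $b'=b_m-b_l$. By \eqref{Ekernel}, the kernel of the operator above is bounded uniformly in $\tau$ and in its two variables $(x,x'')$.

Consider first the multiplicative part of $\V_l(\tau)$. Up to a factor of constant modulus, its contribution to the kernel is the Fourier transform of a function in a bounded subset of $\Sc$, evaluated at
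$$\frac{x-(\tau+\sigma_1)b}{2\sigma_1}+\frac{x''+\tau b'}{2\sigma_2}.$$
This point tends to infinity with $\tau$ unless $b/\sigma_1=b'/\sigma_2$, which happens only on a null set of $(\sigma_1,\sigma_2)$. For the part of $\V_l(\tau)$ with a Schwartz kernel, the two summands are separate Fourier variables, and the first tends to infinity.

In both cases the kernel tends to zero pointwise as $\tau\to\infty$. By dominated convergence, so does the Hilbert--Schmidt norm from $X^*$ to $X$. This proves the claim.

\emph{Step 3: conclusion.} Write $1+k=(1+k^d)(1+h)$ with $h=(1+r^d)k^o$. Since $r^d=-k^d(1+r^d)$,
$$h^2=(1+r^d)\big(k^ok^o-k^ok^d(1+r^d)k^o\big).$$
By Step 2, $|h^2|<1$ for large $t_1$. Hence $1-h^2$, $1+h$, and $1+k$ are invertible in $1+\A([t_1,\infty))$.

Finally, split $[1,\infty)$ at $t_1$. Then $1+k$ is block triangular. Its first diagonal block is invertible because $[1,t_1]$ is bounded, and we have just inverted the second. The off-diagonal block of the inverse is $-(1+k_{22})^{-1}k_{21}(1+k_{11})^{-1}$, which also lies in $\A$.
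\end{proof}

Let $\V$ have local decay. Taking adjoints and using
$$(1+G_\adv\V^*)^{-1}=1-G_\adv(1+\V^*G_\adv)^{-1}\V^*,$$
we see that $(1+G_\adv\V^*)^{-1}-1$ has a kernel supported in $t\le s$ and bounded by $C\langle t-s\rangle^{-d/2}$. By \eqref{smoothing}, the operator
\begin{equation}\label{Oret}
\Omega[\V]=1-iA^*\V(1+G_\ret\V)^{-1}A
\end{equation}
is bounded on $L^2$, and its adjoint is
\begin{equation}\label{Oadv}
\Omega[\V]^*=1+iA^*\V^*(1+G_\adv\V^*)^{-1}A.
\end{equation}

If $\phi(t)=\Omega(t,0)f$, then $u(t)=A(t)\phi(t)$ solves $u+G_\ret\V u=Af$. Hence $u\in L^2_tX$, and $\phi(t)\to\Omega[\V]f$ in $L^2$. For real multiplicative $\V$, it follows that $\Omega[\V]=W^*$ is an isometry, so $W$ is unitary.

Likewise, let $u=(1+G_\adv\V^*)^{-1}Af$ and
\begin{equation}\label{back}
\phi(t)=f+i\int_t^\infty A(s)^*\V(s)^*u(s)\,ds.
\end{equation}
Then $u(t)=A(t)\phi(t)$, and $\phi$ solves \eqref{inter} with $\V^*$ in place of $\V$. It is bounded in $L^2$, tends to $f$ as $t\to\infty$, and equals $\Omega[\V]^*f$ for $t\le2$.

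\subsection{The structure of the wave operators}
The following estimate is the main step. It will be important that it is linear in the H\"older constant $L$. Set $n=\lfloor d/2\rfloor$.

\begin{proposition}\label{structure}
Let $1/2<\gamma<\beta<3/4$ and $L\ge1$. Suppose that $\V$ is admissible, has local decay, and satisfies
$$\|\V(t)-\V(s)\|_*\le L|\log(t/s)|^\beta.$$
Then each of $\Omega[\V]-1$ and $\Omega[\V]^*-1$ has an integral kernel $\sum_TB_T(x,y)$, summed over $T=2,4,8,\dots$, such that
\begin{equation}\label{shell}
\sup_y\Big\|\Big\langle\frac{|x|^2-|y|^2}T\Big\rangle^{\gamma}\Big\langle\frac{x-y}T\Big\rangle^{n}B_T(x,y)\Big\|_{L^2_x}\le CL\,T^{(1-d)/2}.
\end{equation}
Consequently,
\begin{equation}\label{tame}
\|\Omega[\V]\|_{L^1\to L^1}+\|\Omega[\V]\|_{L^\infty\to L^\infty}\le CL.
\end{equation}
The constant $C$ depends on $\V$ only through its bounds in $\Pot$ and the norm of $(1+G_\ret\V)^{-1}-1$ in $\A$.
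\end{proposition}
\begin{proof}
We treat \eqref{Oret} and \eqref{Oadv} together. Thus $G$ is $G_\ret$ or $G_\adv$, and in the second case we rename $\V^*$ as $\V$. By \eqref{weights}, both $G$ and $(1+G\V)^{-1}$ preserve bounds of the form $O(t^a)$ for $-d/2\le a<d/2-1$. The same holds for their restrictions to subintervals. Below, $\nu$ is a multi-index with $|\nu|\le n$. The exponents $a=|\nu|-d/2$ and $a=|\nu|-d/2+\beta$ both lie in the permitted range.

\emph{Step 1: the kernel.} Fix $y$ and let $u^0(t)=A(t)\delta_y$. Its components are $e^{-ib_j\cdot y/2}\Gamma_t(\cdot-y)$, so $\|u^0(t)\|_X\les t^{-d/2}$. Put
$$u=(1+G\V)^{-1}u^0,\qquad F=\V u,\qquad\text{so that}\quad u=u^0-GF.$$
For $f\in L^1\cap L^2$, the function $Af$ is the Bochner integral in $L^2_tX$ of $f(y)u^0$ over $y$. So the kernel we seek is $\mp iA^*F$, viewed as a function of $x$ and $y$. This is a first Born term with source $F$.

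Choose $\chi\in C_c^\infty(1/2,2)$ with $\sum_T\chi(t/T)=1$ for $t\ge2$. Dropping the factor $\mp i$, we set
$$B_T=\int\chi(t/T)A(t)^*F(t)\,dt.$$
All the estimates below are uniform in $y$.

\emph{Step 2: moments in $x-y$.} Let $J_t=x-y+2it\nabla$. Its components commute, and
$$J_tA(t)=A(t)(x-y),\qquad J_tE(t,s)=E(t,s)J_s,\qquad J_tu^0(t)=0.$$
For $Q\in\Pot$ and $t\ge1$, the iterated commutators $\ad_{J_t}^\nu Q$ do not depend on $y$, and
\begin{equation}\label{leibniz}
J_t^\nu Q=\sum_{\mu\le\nu}\binom\nu\mu(\ad_{J_t}^{\nu-\mu}Q)J_t^\mu,\qquad\|\ad^\nu_{J_t}Q\|_{X\to X^*}\les t^{|\nu|}\|Q\|_*.
\end{equation}
Hence, for $\nu\ne0$,
$$(1+G\V)J^\nu u=-G\sum_{\mu<\nu}\binom\nu\mu(\ad_J^{\nu-\mu}\V)J^\mu u.$$
By induction on $|\nu|$,
\begin{equation}\label{moments}
\|J_t^\nu u(t)\|_X+\|J_t^\nu F(t)\|_{X^*}\les t^{|\nu|-d/2}.
\end{equation}

To justify the induction, first truncate $\V$ to a bounded time interval. The Picard iteration then converges in the norm $\sum_\nu\|J_t^\nu u\|_X$, so all the quantities are finite. The bounds do not depend on the truncation. The truncated solutions converge to $u(t)$ in $X$ for each $t$, so the bounds pass to the limit.

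Now $(x-y)^\nu B_T=\int\chi(t/T)A(t)^*J_t^\nu F(t)\,dt$. By \eqref{smoothing} and \eqref{moments},
\begin{equation}\label{size}
\|(x-y)^\nu B_T\|_{L^2}\les T^{|\nu|+(1-d)/2}.
\end{equation}

\emph{Step 3: the pseudoconformal symmetry.} Let $0<\theta\le1/16$ and put
$$\rho(x)=|x|^2-|y|^2,\qquad Z_\theta=e^{-i\theta\rho/4},\qquad I=[1,1/(2\theta)].$$
For $t\in I$ define
$$\kappa=\frac1{1-\theta t}\in[1,2],\qquad t^*=\kappa t,\qquad
(\Lambda_tg)(x)=\kappa^{d/2}e^{i\theta(|y|^2-\kappa|x|^2)/4}g(\kappa x).$$
Thus $1/t^*=1/t-\theta$ and $dt^*=\kappa^2dt$. The formula for $\Gamma_t$ gives $e^{-itH_0}Z_\theta=\Lambda_te^{-it^*H_0}$. Since $Z_\theta$ commutes with multiplication operators, and $Z_\theta\delta_y=\delta_y$, we obtain
\begin{equation}\label{cov}
\begin{gathered}
Z_\theta A(t^*)^*=A(t)^*\Lambda_t,\qquad\Lambda_tE(t^*,s^*)=E(t,s)\Lambda_s,\\
\Lambda_tJ_{t^*}=J_t\Lambda_t,\qquad\Lambda_tu^0(t^*)=u^0(t).
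\end{gathered}
\end{equation}
The unitary operators $\Lambda_t^{\pm1}$ are uniformly bounded on $X$ and on $X^*$. For $t\in I$, set
$$\tilde u(t)=\Lambda_tu(t^*),\qquad\tilde\V(t)=\kappa^2\Lambda_t\V(t^*)\Lambda_t^{-1},\qquad\tilde F(t)=\tilde\V(t)\tilde u(t)=\kappa^2\Lambda_tF(t^*).$$
By \eqref{cov}, $\tilde u$ and $\tilde F$ also satisfy \eqref{moments}.

We have $\kappa-1\le2\theta t$ and $\theta\le\theta t$. So $\|\kappa^2\Lambda_tQ\Lambda_t^{-1}-Q\|_*\les\theta t$ for $Q$ in a bounded subset of $\Pot$. Together with the H\"older condition, this gives
\begin{equation}\label{Vdiff}
\|\tilde\V(t)-\V(t)\|_*\les L(\theta t)^\beta.
\end{equation}

Apply $\Lambda_t$ to the equation $u=u^0-GF$ at time $t^*$, and change variables using \eqref{cov}. Recall that $F(t)=0$ for $t\le2$. On $I$ we get
$$\tilde u=u^0-G(1_I\tilde F)-\tilde e,\qquad u=u^0-G(1_IF)-e,$$
where
$$\tilde e(t)=\Lambda_t\big[G(1_{[1/\theta,\infty)}F)\big](t^*),\qquad e=G(1_{[1/(2\theta),\infty)}F).$$
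Both $e$ and $\tilde e$ vanish in the retarded case. In the advanced case, the integration variable $s$ satisfies $1\le(2\theta s)^\beta$. So \eqref{weights} and \eqref{moments} give
$$\|J_t^\nu e(t)\|_X+\|J_t^\nu\tilde e(t)\|_X\les(\theta t)^\beta t^{|\nu|-d/2}.$$

The difference $D=\tilde u-u$ satisfies, on $I$,
$$(1+G1_I\V)D=-G1_I(\tilde\V-\V)\tilde u+e-\tilde e.$$
By \eqref{leibniz} and \eqref{Vdiff}, applying $J_t^\nu$ to the right-hand side gives a function of size $O(L(\theta t)^\beta t^{|\nu|-d/2})$ in $X$. The induction of Step 2 yields the same bound for $J_t^\nu D$. Since $\tilde F-F=\V D+(\tilde\V-\V)\tilde u$, we conclude that
\begin{equation}\label{Fdiff}
\|J_t^\nu(\tilde F-F)(t)\|_{X^*}\les L(\theta t)^\beta t^{|\nu|-d/2},\qquad t\in I.
\end{equation}

\emph{Step 4: decay in $\rho$.} Let $\theta\le1/(8T)$. By \eqref{cov},
$$Z_\theta(x-y)^\nu B_T=\int_I\chi(t^*/T)A(t)^*J_t^\nu\tilde F(t)\,dt.$$
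The difference $\chi(t^*/T)-\chi(t/T)$ is $O(\theta T)$, and both cutoffs are supported in $T/4\le t\le2T$. Therefore \eqref{smoothing}, \eqref{moments}, and \eqref{Fdiff} give
$$\|(Z_\theta-1)(x-y)^\nu B_T\|_{L^2}\les L(\theta T)^\beta T^{|\nu|+(1-d)/2}.$$
The mean of $|Z_\theta-1|^2$ over $0<\theta<\theta_0$ is at least $1$ wherever $\theta_0|\rho|\ge8$. Taking $\theta_0=8/(2^kT)$ with $k\ge6$, we obtain
$$\big\|1_{\{|\rho|\ge2^kT\}}(x-y)^\nu B_T\big\|_{L^2}\les L\,2^{-k\beta}\,T^{|\nu|+(1-d)/2}.$$
Since $\gamma<\beta$, this and \eqref{size} imply \eqref{shell}.

\emph{Step 5: summation.} We have $2n\ge d-1$. By \eqref{shell} and the Cauchy--Schwarz inequality,
$$\|B_T\|_{L^1}\les L\,(T^{1-d}I_T)^{1/2},\qquad I_T=\int\langle\rho/T\rangle^{-2\gamma}\langle(x-y)/T\rangle^{1-d}\,dx.$$
Write $x=y+r\omega$ with $|\omega|=1$, so that $\rho=r^2+2r\,y\cdot\omega$. Put $\lambda=|y|/T$.

For $r\le4|y|$ we integrate first in $\omega$. Since $d\ge3$, a coordinate of $\omega$ has bounded density. Since $2\gamma>1$, it follows that $\int\langle\rho/T\rangle^{-2\gamma}d\omega\les T/(r|y|)$. This region contributes at most a constant times
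$$T^{d-1}\lambda^{-1}\int_0^{4\lambda}r^{d-2}\langle r\rangle^{1-d}\,dr\les T^{d-1}\lambda^{-1}\log(1+16\lambda^2).$$
For $r>4|y|$ we have $\rho\ge r^2/2$. Since $1<4\gamma<d$, this region contributes at most a constant times
$$T^{2\gamma}\int_0^\infty r^{d-1-4\gamma}\langle r/T\rangle^{1-d}\,dr\les T^{d-2\gamma}.$$
Hence
$$\sum_T\|B_T\|_{L^1}\les L\sum_T\Big(\lambda^{-1/2}\log^{1/2}(1+16\lambda^2)+T^{1/2-\gamma}\Big)\les L.$$
The last bound is uniform in $y$, because $\lambda$ runs through a geometric sequence.

So $\Omega[\V]$ and its adjoint are bounded on $L^1$, with norms at most $CL$. By duality this is \eqref{tame}.
\end{proof}

\subsection{Proofs of the main statements}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{finite}, we may multiply the $V_j$ by a smooth function of $t$ that vanishes for $t\le\max(t_0,4)$ and equals $1$ for large $t$. Let $\V=\operatorname{diag}(V_j)$.

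For Schwartz functions, $\|\phi\|_N\les\|\phi\|_{L^\infty}^{1-\epsilon}\|\phi\|_{N'}^\epsilon$ with $N'=N'(N,\epsilon)$. So \eqref{holder} holds in the norm $\|\cdot\|_*$ with any smaller exponent. The condition $|1/p-1/2|<\alpha$ is strict, so we may assume that \eqref{holder} holds in that norm with the exponent $\alpha$ itself.

Proposition \ref{decay}, with $P=0$, shows that $\V$ has local decay. Hence $W$ is unitary and $W^*=\Omega[\V]$. If $\alpha>1/2$, Proposition \ref{structure} and interpolation finish the proof.

Let $\alpha\le1/2$ and $\vartheta=2|1/p-1/2|<2\alpha$. Choose $\beta\in(1/2,3/4)$ with $\vartheta\beta<\alpha$. Let $\V^k$ be a mollification of $\V$ in the variable $\log t$, at scale $2^{-k}$. For large $k$ these matrices are admissible and uniformly bounded in $\Pot$. Moreover,
$$\sup_t\|\V^k(t)-\V(t)\|_*\les2^{-k\alpha},\qquad
\|\V^k(t)-\V^k(s)\|_*\les2^{k(\beta-\alpha)}|\log(t/s)|^\beta.$$
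In particular, they have local decay with uniform constants for $k\ge k_0$.

The resolvent identity, applied in \eqref{Oret}, gives
$$\|\Omega[\V^k]-\Omega[\V]\|_{L^2\to L^2}\les2^{-k\alpha}.$$
By \eqref{tame}, $\Omega[\V^k]$ has norm $O(2^{k(\beta-\alpha)})$ on $L^1$ and on $L^\infty$. The Riesz--Thorin theorem now gives
$$\|\Omega[\V^{k+1}]-\Omega[\V^k]\|_{L^p\to L^p}\les2^{k(\vartheta\beta-\alpha)}.$$
These bounds are summable, so $W^*$ is bounded on $L^p$. The range of $p$ is symmetric under duality, so the same is true of $W$.
\end{proof}

For Theorem \ref{boundstates} we need projections that follow the bound states to high accuracy.

\begin{lemma}\label{adiabatic}
Under the hypotheses of Theorem \ref{boundstates}, fix $j$ and $m\ge1$, and put $h_j(t)=H_0+V_j(t)$. For large $t$ there are orthogonal projections $P_j(t)$ with the following properties.
\begin{enumerate}
\item[(i)] The kernels of $(t\partial_t)^lP_j(t)$ are bounded in $\Sc(\R^{2d})$, for every $l\ge0$.
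\item[(ii)] The kernel of $t^m\big(i\dot P_j-[h_j,P_j]\big)$ is bounded in $\Sc(\R^{2d})$.
\item[(iii)] Every accumulation point of $V_j(t)-iP_j(t)$ has the form $Q-iP$ of Lemma \ref{symbol}.
\end{enumerate}
\end{lemma}
\begin{proof}
The limit potentials form a compact set, on which $1+R_0(0)Q$ is invertible. By continuity, there is $\delta>0$ such that $h_j(t)$ has no spectrum in $[-2\delta,0)$ for large $t$. Fix a circle $\mathcal C$ through $-\delta$ that encloses the negative spectrum of all these operators and stays at a positive distance from their spectra.

For a selfadjoint $Q\in\Pot$ close to some $V_j(t)$, let $P[Q]$ be the Riesz projection of $H_0+Q$ associated with $\mathcal C$. Expand the resolvent to order $2l$. The terms containing only $R_0$ are holomorphic inside $\mathcal C$, so
$$P[Q]=-\frac1{2\pi i}\oint_{\mathcal C}(R_0(z)Q)^l(H_0+Q-z)^{-1}(QR_0(z))^l\,dz.$$
Each factor $R_0Q$ or $QR_0$ gains two derivatives and arbitrary polynomial decay. Since $l$ is arbitrary, $P[Q]$ has a Schwartz kernel that depends smoothly on $Q$. All its derivatives in $Q$ are bounded on the bounded subsets of $\Pot$ under consideration.

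Say that a $\Pot$-valued function has \emph{order $-a$} if its $l$-th derivative is $O(t^{-a-l})$ in every seminorm, for every $l$. Following \cite{Ne}, define for large $t$
$$K^{(-1)}=0,\qquad P^{(k)}=P[V_j-K^{(k-1)}],\qquad K^{(k)}=i[\dot P^{(k)},P^{(k)}].$$
Each $P^{(k)}$ has order $0$, and each $K^{(k)}$ is selfadjoint of order $-1$. If $K^{(k)}-K^{(k-1)}$ has order $-k-1$, then so does $P^{(k+1)}-P^{(k)}$, and hence $K^{(k+1)}-K^{(k)}$ has order $-k-2$. By induction, this holds for every $k\ge0$.

Take $P_j=P^{(m)}$. It commutes with $h_j-K^{(m-1)}$, and $[K^{(m)},P_j]=i\dot P_j$. Therefore
$$i\dot P_j-[h_j,P_j]=[K^{(m)}-K^{(m-1)},P_j],$$
which proves (ii). Property (i) is clear, and (iii) holds because $K^{(m-1)}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundstates}]
In this proof, $\Omega(t,s)=e^{itH_0}U(t,s)e^{-isH_0}$ always refers to the original potential.

Let $\Sigma$ be the space with norm $\sum_{|\mu|+|\nu|\le d}\|x^\mu\partial^\nu f\|_{L^2}$, and let $\Sigma^*$ be its dual. Then $\Sigma\subset L^p\subset\Sigma^*$ for $1\le p\le\infty$. The commutator of $H_0+V(t)$ with $x^\mu\partial^\nu$ is a sum of terms with bounded coefficients, each of which has either a smaller $|\mu|+|\nu|$, or the same $|\mu|+|\nu|$ and a smaller $|\mu|$. By induction and duality, there is $N$ such that
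\begin{equation}\label{growth}
\|A_j(t)\Omega(t,0)\|_{\Sigma^*\to\Sigma^*}=\|\Omega(0,t)A_j(t)^*\|_{\Sigma\to\Sigma}\les t^N,\qquad t\ge1.
\end{equation}

Apply Lemma \ref{adiabatic} with $m=2N+2$. Let $\V$ be the matrix $\operatorname{diag}(V_j-iP_j)$, multiplied by a smooth cutoff to large times. It is Lipschitz in $\log t$. By Propositions \ref{decay} and \ref{structure}, $\Omega[\V]^*$ is bounded on every $L^p$.

Take $f\in L^2\cap L^p$, and define $\phi$ and $u=(u_j)$ by \eqref{back}. Let $t_1$ be large enough that the cutoff equals $1$ on $[t_1,\infty)$, and put $\psi(t)=\Omega(0,t)\phi(t)$. Lemma \ref{finite}, applied to both evolutions, gives
\begin{equation}\label{psi1}
\|\psi(t_1)\|_{L^p}\le C(t_1)\|f\|_{L^p}.
\end{equation}
Moreover, $\psi$ is bounded in $L^2$ and $\psi(t)\to Wf$. Put $p_j=P_ju_j$. For $t\ge t_1$, the equations for $\Omega$ and $\phi$ give
\begin{equation}\label{psidot}
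\dot\psi(t)=\sum_j\Omega(0,t)A_j(t)^*p_j(t).
\end{equation}

Since $i\dot u_j=(h_j+iP_j)u_j+\sum_{l\ne j}E_{jl}(t,t)\V_l^*u_l$, we have
$$i\dot p_j=(h_j+i)p_j+e_j,\qquad
e_j=\big(i\dot P_j-[h_j,P_j]\big)u_j+\sum_{l\ne j}P_jE_{jl}(t,t)\V_l^*u_l.$$
The operator $E_{jl}(t,t)$ is a modulation composed with the translation by $t(b_l-b_j)$. Hence, for $l\ne j$, the kernel of $P_jE_{jl}(t,t)\V_l^*$ tends to zero in $\Sc(\R^{2d})$ faster than any power of $t$.

Let $Y=\sup_{t\ge t_1}\|\psi(t)\|_{\Sigma^*}$, which is finite. Since $u_j=A_j(t)\Omega(t,0)\psi$, Lemma \ref{adiabatic} and \eqref{growth} give $\|e_j(t)\|_{L^2}\les t^{N-m}Y$.

As $h_j$ is selfadjoint, $\frac d{dt}\|p_j\|_{L^2}\ge\|p_j\|_{L^2}-\|e_j\|_{L^2}$. As $p_j$ is bounded in $L^2$, it follows that
$$\|p_j(t)\|_{L^2}\le\int_t^\infty e^{t-s}\|e_j(s)\|_{L^2}\,ds\les t^{N-m}Y.$$
The same bound holds in $\Sigma$, because $p_j=P_jp_j$. By \eqref{growth} and \eqref{psidot},
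$$\|\dot\psi(t)\|_\Sigma\le Ct^{-2}Y,$$
where $C$ does not depend on $t_1$ or $f$.

Fix $t_1$ so large that this implies $Y\le2\|\psi(t_1)\|_{\Sigma^*}$. Then
$$\|Wf-\psi(t_1)\|_\Sigma\les\|\psi(t_1)\|_{\Sigma^*}\les\|\psi(t_1)\|_{L^p}.$$
Together with \eqref{psi1}, this shows that $W$ is bounded on $L^p$ for $1\le p\le\infty$. The bound for $W^*$ follows by duality.
\end{proof}

\subsection{Proofs of Theorems \ref{sharp} and \ref{periodic}}
Both proofs use the same pair of wave packets. The first is a thin spherical shell. The second is the packet that it becomes after absorbing energy $m$, and it fills a region of full dimension.

\begin{lemma}\label{packets}
Let $m\ne0$ and $\hat f,\hat g\in C_c^\infty(\R^d\setminus\{0\})$, with $|\xi|^2>m$ on the support of $\hat g$. For $R\ge1$ put
$$f_R=e^{iR\sqrt{H_0}}f,\qquad g_R=e^{iR\sqrt{H_0-m}}g.$$
Then
\begin{equation}\label{packetnorm}
\|f_R\|_{L^q}\|g_R\|_{L^{q'}}\les R^{1/2-1/q},\qquad1\le q\le2.
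\end{equation}
Moreover, there is $c>0$ such that, for all real $t\notin[cR,R/c]$,
\begin{equation}\label{packettime}
\|e^{-itH_0}f_R\|_X+\|e^{-itH_0}g_R\|_X\les(R+|t|)^{-d}.
\end{equation}
\end{lemma}
\begin{proof}
The standard estimate for the half-wave kernel gives $\|f_R\|_{L^1}\les R^{(d-1)/2}$. The phase $\sqrt{|\xi|^2-m}$ has nondegenerate Hessian, since its radial first and second derivatives are both nonzero. So $\|g_R\|_{L^\infty}\les R^{-d/2}$ by stationary phase. Interpolating with the constant $L^2$ norms gives \eqref{packetnorm}.

Let $t\notin[cR,R/c]$ with $c$ small. For $|x|\le c(R+|t|)$, the phases defining $e^{-itH_0}f_R(x)$ and $e^{-itH_0}g_R(x)$ have $\xi$-gradient of size $R+|t|$. Integration by parts handles this region, and the weight $\langle x\rangle^{-d}$ handles the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For $1\le s\le t\le2s$,
$$\|V(t)-V(s)\|_{L^\infty}\les s^{-\alpha}\min(1,t-s)\le((t-s)/s)^\alpha.$$
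So \eqref{holder} holds. The only limit potential is zero.

By Lemma \ref{finite}, we may cut $V$ off smoothly so that it is admissible. By Proposition \ref{decay} and \eqref{Oadv},
$$W=1+iA^*VA-iA^*V(1+G_\adv V)^{-1}G_\adv VA.$$

Take $m=1$ in Lemma \ref{packets}. We choose $f$ and $g$ so that $|\xi|^2$ lies in a short interval on the support of $\hat f$, and in the translate of that interval by $1$ on the support of $\hat g$. Then $\langle f_R,g_R\rangle=0$.

By \eqref{smoothing} and \eqref{packettime}, the norms of $VAf_R$ and $VAg_R$ in $L^2_tX^*$ are $O(R^{-\alpha})$. Hence
\begin{equation}\label{born}
\langle Wf_R,g_R\rangle=i\mathcal I_R+O(R^{-2\alpha}),\qquad\langle Wg_R,f_R\rangle=i\overline{\mathcal I_R}+O(R^{-2\alpha}),
\end{equation}
where $\mathcal I_R=\langle VAf_R,Ag_R\rangle$.

Choose $w\in C_c^\infty(0,\infty)$ equal to $\tau^{-\alpha}$ on a large compact interval. By \eqref{packettime}, replacing $t^{-\alpha}$ by $R^{-\alpha}w(t/R)$ changes $\mathcal I_R$ by $O(R^{-1})$. Put $\epsilon=|\eta|^2-|\xi|^2-1$ and $\Phi=\hat Q(\eta-\xi)\hat f(\xi)\overline{\hat g(\eta)}$. Integrating in $t$, with $\hat w(\zeta)=\int e^{i\tau\zeta}w(\tau)\,d\tau$, we find
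$$\mathcal I_R=c_dR^{1-\alpha}\iint\big(\hat w(R\epsilon)+\hat w(R(\epsilon+2))\big)e^{iR(|\xi|-\sqrt{|\xi|^2+\epsilon})}\,\Phi\,d\xi\,d\eta+O(R^{-1}),$$
with $c_d>0$.

The term with $\epsilon+2$ is negligible, since $|\epsilon|<1$ on the support of $\Phi$. In the other term, use $\zeta=R\epsilon$ as a variable in place of $|\eta|$. The exponential tends to $e^{-i\zeta/(2|\xi|)}$. By dominated convergence and Fourier inversion,
$$\lim_{R\to\infty}R^\alpha\mathcal I_R=2\pi c_d\iint(2|\xi|)^\alpha\,\Phi\,\delta(|\eta|^2-|\xi|^2-1)\,d\xi\,d\eta.$$

Pick $k\ne0$ with $\hat Q(k)\ne0$, and then $\xi_0\ne0$ with $|\xi_0+k|^2=|\xi_0|^2+1$. The limit is nonzero if $\hat f$ and $\hat g$ are narrow nonnegative bumps at $\xi_0$ and $\xi_0+k$.

Both quantities in \eqref{born} then have size $R^{-\alpha}$. If $W$ is bounded on $L^p$, apply \eqref{packetnorm} with $q=\min(p,p')$ to the first of them if $p<2$, and to the second if $p>2$. We obtain $R^{-\alpha}\les R^{-|1/p-1/2|}$, so $|1/p-1/2|\le\alpha$.
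\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
After rescaling, the period is $2\pi$. Both $W_\pm$ exist by Cook's argument, and $U(2\pi,0)W_\pm=W_\pm e^{-2\pi iH_0}$. So $S$ and $S^*$ commute with $\Theta(H_0)$ for every bounded $1$-periodic Borel function $\Theta$.

\emph{Step 1: all scattering is elastic.} Let $l\ge0$ and $l+m\ge0$ be integers, with $m\ne0$. Take $\hat f$ supported where $l<|\xi|^2<l+1$, and $\hat g$ supported where $l+m<|\xi|^2<l+m+1$. Let $\Theta$ be the $1$-periodic extension of the square root from $[l,l+1)$. Then $f_R=e^{iR\Theta(H_0)}f$ and $g_R=e^{iR\Theta(H_0)}g$.

By Cook's estimate and \eqref{packettime}, $W_-f_R-f_R$ and $W_-g_R-g_R$ tend to zero in $L^2$. Hence
$$\langle Wf_R,g_R\rangle=\langle S^*f_R,g_R\rangle+o(1)=\langle S^*f,g\rangle+o(1).$$
In the same way, $\langle Wg_R,f_R\rangle=\langle S^*g,f\rangle+o(1)$.

By \eqref{packetnorm}, the first quantity tends to zero if $p<2$, and the second does if $p>2$. Since $l$ and $m$ are arbitrary, in either case $S^*$ is block diagonal with respect to the spectral intervals $(l,l+1)$ of $H_0$. On each block, $e^{i\tau H_0}$ agrees with a $1$-periodic function of $H_0$. So $S$ commutes with $e^{i\tau H_0}$ for every $\tau$.

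The scattering operator of the shifted potential $V(\cdot+\tau)$ is $e^{-i\tau H_0}Se^{i\tau H_0}$. It therefore equals $S$.

\emph{Step 2: $S$ determines $V(0)$.} Let $\hat f,\hat g\in C_c^\infty$. Put $f^b=e^{ib\cdot x/2}f$, and define $g^b$ likewise, where $b=|b|\omega$ is large. By Galilean invariance and nonstationary phase,
$$\|V(t)e^{-itH_0}f^b\|_{L^2}=\|V(t,\cdot+tb)e^{-itH_0}f\|_{L^2}\les\langle tb\rangle^{-2}.$$
Cook's estimate then gives $\|U(t,0)W_-f^b-e^{-itH_0}f^b\|_{L^2}\les|b|^{-1}$, uniformly in $t$. Consequently,
\begin{align*}
\langle(S-1)f^b,g^b\rangle&=-i\int_\R\langle U(t,0)W_-f^b,V(t)e^{-itH_0}g^b\rangle\,dt\\
&=-i\int_\R\langle V(t,\cdot+tb)e^{-itH_0}f,e^{-itH_0}g\rangle\,dt+O(|b|^{-2}).
\end{align*}
Substituting $t=s/|b|$ and using dominated convergence, we get
$$\lim_{|b|\to\infty}|b|\,\langle(S-1)f^b,g^b\rangle=-i\int_\R\langle V(0,\cdot+s\omega)f,g\rangle\,ds.$$

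Thus $S$ determines the X-ray transform of $V(0)$, and hence $V(0)$ itself. By Step 1, $V(\tau)=V(0)$ for every $\tau$.
\end{proof}

\end{document}
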